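\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\csm}{c^{\mathrm{sm}}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\fg}{\widehat{\mathfrak{g}}}
\newcommand{\fm}{\widehat{\mathfrak{m}}}
\newcommand{\fn}{\widehat{\mathfrak{n}}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
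\newtheorem{ques}[thm]{Question}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Jacquet modules of $L$-packets]{Jacquet modules of $L$-packets and Hiraga's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hiraga conjectured that the Aubert involution exchanges the two copies of $\SL_2$ in a local Arthur parameter. The involution is built from Jacquet modules, which have been described in terms of $L$-parameters for classical groups and for unipotent representations. In this paper, we treat an arbitrary quasi-split $p$-adic group and any local Langlands correspondence with four standard properties, the main one being Langlands' formula for Plancherel measures. We show that the Jacquet modules of the character of an $L$-packet are given by Euler characteristics of Springer fibers. We deduce that the Aubert involution acts on these characters as a Fourier transform, and that Hiraga's conjecture holds for the packets defined by Vogan's geometric character formula.
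\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $F$ be a $p$-adic field with residue field of order $q$ and Weil group $W_F$, and let $G$ be a quasi-split connected reductive group over $F$. We write $R(G)$ for the complexified Grothendieck group of smooth representations of $G(F)$ of finite length, and $\Phi(G)$ for the set of classes of $L$-parameters $\phi:W_F\times\SL_2(\BC)\to{}^LG$. A local Langlands correspondence attaches to $\phi$ an $L$-packet $\Pi_\phi$ and a virtual representation $\Theta_\phi\in R(G)$, which we call the character of the packet. For discrete $\phi$, it is the sum of the members of $\Pi_\phi$, weighted in proportion to their formal degrees. In general, it is parabolically induced from such a sum. The precise normalization is that of the formal degree conjecture (\cite{HII08}); see Definition \ref{def Theta}. These are the virtual representations which are expected to form a basis of the stable ones.

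Parabolic induction of $\Theta_\phi$ amounts to composing $\phi$ with an inclusion of $L$-groups. The adjoint operation is much less transparent.

\begin{ques}\label{ques Jacquet}
Can the Jacquet modules of $\Theta_\phi$ be computed from $\phi$?
\end{ques}

For representations with Iwahori-fixed vectors, and more generally for unipotent representations, an answer comes from the geometry of Hecke algebras (\cite{KL87, Lus95a}). For symplectic and split odd special orthogonal groups, Atobe computed the Jacquet modules of all tempered representations (\cite{Ato20}), building on work of M{\oe}glin and Xu which uses twisted endoscopy. Neither method applies to an arbitrary parameter of an arbitrary group.

One reason to want a general answer is the Aubert involution $D$ of $R(G)$. It is an alternating sum of representations induced from Jacquet modules, and it sends an irreducible representation $\pi$ to $\pm\wh\pi$ with $\wh\pi$ irreducible (\cite{Aub95}). Recall that a local Arthur parameter is a homomorphism
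\[
\psi:W_F\times\SL_2(\BC)\times\SL_2(\BC)\to{}^LG
\]
whose restriction to $W_F$ is a bounded $L$-parameter and which is algebraic on the other two factors. We put $d_w=\mathrm{diag}(|w|^{1/2},|w|^{-1/2})$ and
\[
\phi_\psi(w,g)=\psi(w,g,d_w),\qquad \wh\psi(w,g_1,g_2)=\psi(w,g_2,g_1).
\]

\begin{conj}[Hiraga, \cite{Hir04}]\label{conj Hiraga}
The local Arthur packets satisfy $\Pi_{\wh\psi}=\{\wh\pi\mid\pi\in\Pi_\psi\}$.
\end{conj}

This is known for quasi-split symplectic and orthogonal groups (see \cite{Xu17}). For a general group, the available construction of $\Pi_\psi$ is the geometric one of Vogan (\cite{Vog93, CFMMX22}); see \cite{CHL26} for recent work on its relation to Arthur's construction. The $L$-parameters with a given infinitesimal parameter $\lambda$ are the orbits of a reductive group on a vector space $V_\lambda$, and $D$ is expected to correspond to the Fourier transform on $V_\lambda$. The resulting duality of orbits describes $D$ for general linear groups by a theorem of M{\oe}glin and Waldspurger (\cite{MW86}). The analogue for graded Hecke algebras is due to Evens and Mirkovi\'c (\cite{EM97}).

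Both Question \ref{ques Jacquet} and Conjecture \ref{conj Hiraga} presuppose a local Langlands correspondence. We assume that one is given for the discrete series of $G$ and of its Levi subgroups, and that it is compatible with unramified twists, with the Weyl group, with cuspidal support, and with Plancherel measures (Hypothesis \ref{hyp LLC}). We do not assume any endoscopic character identity or the Kazhdan--Lusztig hypothesis, and $p$ is arbitrary. Our main result answers Question \ref{ques Jacquet} in this generality.

\begin{thm}\label{thm main intro}
Assume Hypothesis \ref{hyp LLC}. Let $P=MN$ be a standard parabolic subgroup of $G$ and let $\phi\in\Phi(G)$. Then the normalized Jacquet module of $\Theta_\phi$ along $P$ is
\[
r_M^G(\Theta_\phi)=\sum_{\phi'\in\Phi(M)}\chi(\CP_{\phi,\phi'})\,\Theta_{\phi'}.
\]
Here $\chi$ is the Euler characteristic, and $\CP_{\phi,\phi'}$ is the variety of conjugates of ${}^LP$ which contain the Weil--Deligne form of $\phi$ and whose Levi quotient receives the parameter $\phi'$.
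\end{thm}

The Fourier transform of constructible functions on $V_\lambda$ defines a linear operator $\CF$ on the span of the parameters with infinitesimal parameter $\lambda$ (see \S\ref{sec Fourier}). We extend $\phi\mapsto\Theta_\phi$ linearly. Let $\epsilon_\lambda=(-1)^{k}$, where $k$ is the semisimple $F$-rank of a smallest Levi subgroup through whose $L$-group $\lambda$ factors.

\begin{thm}\label{thm Fourier intro}
Assume Hypothesis \ref{hyp LLC}. If $\phi\in\Phi(G)$ has infinitesimal parameter $\lambda$, then $D(\Theta_\phi)=\epsilon_\lambda\Theta_{\CF\phi}$.
\end{thm}

Let $\Eu_{\phi'}(\phi)$ be the local Euler obstruction of the closure of the orbit of $\phi'$ along the orbit of $\phi$. This matrix is unitriangular, so the equations
\begin{equation}\label{eqn eta}
\Theta_\phi=\sum_{\phi'}\Eu_{\phi'}(\phi)\,\eta_{\phi'}
\end{equation}
define elements $\eta_\phi\in R(G)$. This is Vogan's formula relating the characters of his microlocal packets to standard characters. We take it as a definition, and we let $\Pi_\psi$ be the set of irreducible representations which occur in $\eta_{\phi_\psi}$.

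\begin{thm}\label{thm Hiraga intro}
Assume Hypothesis \ref{hyp LLC}. Then $D(\eta_{\phi_\psi})=\pm\eta_{\phi_{\wh\psi}}$ for every local Arthur parameter $\psi$ of $G$. In particular, Conjecture \ref{conj Hiraga} holds for the packets defined by \eqref{eqn eta}.
\end{thm}

The proof of Theorem \ref{thm main intro} has three steps. First, we show that the Jacquet modules of a combination of discrete series are determined by their images, modulo induced representations, on the maximal Levi subgroups (Lemma \ref{lemma rigidity}). Second, for the combination weighted by formal degrees, these images are residues of the $\mu$-function of Harish-Chandra in one variable (Theorem \ref{thm residue}). These two steps use no Langlands correspondence. Third, we identify the residues of the corresponding $\gamma$-factors with Euler characteristics (Proposition \ref{prop Euler}).

Residues of the $\mu$-function were related to discrete series by Heiermann and Opdam (\cite{Hei04, Opd04}), and to discrete $L$-parameters by Heiermann (\cite{Hei06}). Reeder used the geometry of Springer fibers to compute formal degrees of unipotent representations (\cite{Ree00}); our argument goes in the opposite direction. The third step uses the interpolation method for Chern--Schwartz--MacPherson classes of Rim\'anyi and Varchenko, in the form given by Feh\'er and Rim\'anyi (\cite{FR18}).

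We mention two limitations. Our theorems concern characters of packets, and do not give the Jacquet modules of their individual members. Also, we do not prove that the multiplicities in $\eta_\phi$ are microlocal multiplicities of simple perverse sheaves. That is a matter for the Kazhdan--Lusztig hypothesis.

The paper is arranged as follows. In \S\ref{sec Setup}, we fix notation, state Hypothesis \ref{hyp LLC}, and reduce the main theorem to maximal Levi subgroups. In \S\ref{sec residue}, we prove the residue formula. In \S\ref{sec Euler}, we compute the Euler characteristics and prove Theorem \ref{thm main intro}. In \S\ref{sec Fourier}, we prove Theorems \ref{thm Fourier intro} and \ref{thm Hiraga intro} and work out an example.

\section{Setup}\label{sec Setup}

We fix a Borel pair of $G$ over $F$, with relative Weyl group $W$. All Levi subgroups are standard. For a Levi subgroup $M$, we write $P=MN$ for the standard parabolic subgroup, $W_M$ for the Weyl group, and $\rk(M)$ for the semisimple $F$-rank. We say that $M$ is maximal if $\rk(M)=\rk(G)-1$.

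We take ${}^LG=\wh G\rtimes\Gamma$, where $\Gamma$ is the Galois group of a finite Galois extension splitting $G$. The Lie algebras of $\wh G$, $\wh M$, and $\wh N$ are $\fg$, $\fm$, and $\fn$. We identify $W$ with the $\Gamma$-fixed part of the Weyl group of $\wh G$ and represent its elements in $\wh G^\Gamma$. Euler characteristics are taken with compact supports.

\subsection{Representations}

Let $\wh A_M$ be the identity component of $Z(\wh M)^\Gamma$. Its cocharacter lattice is the group $X^*(M)$ of $F$-rational characters of $M$. There is a surjection with finite kernel from $\wh A_M$ to the group of unramified characters of $M(F)$, sending $\kappa(q^s)$ to $|\kappa|^s$ for $\kappa\in X^*(M)$. We write $\sigma_z$ for the twist of $\sigma$ by $z\in\wh A_M$.

The exponent of an irreducible representation $\sigma$ of $M(F)$ is the element $\nu\in X^*(M)\otimes\R$ for which $\sigma_{q^{-\nu}}$ has unitary central character. We say that $\nu$ is \emph{positive} if $\tr(\ad\,\nu\,|\,\fn)>0$. An element of $R(M)$ is positive if it is a linear combination of irreducible representations with positive exponents. In particular, $0$ is positive.

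Let $i_M^G$ and $r_M^G$ be normalized parabolic induction and the normalized Jacquet functor. They are transitive. By \cite[Lemma 5.4]{BDK86}, we have $i_{wL}^G\circ w=i_L^G$ when $L$ and $wL$ are both standard, and
\begin{equation}\label{eqn geometric lemma}
r_M^G\circ i_L^G=\sum_{w}i^M_{M\cap wL}\circ w\circ r^L_{L\cap w^{-1}M},
\end{equation}
where $w$ runs over the shortest representatives of $W_M\backslash W/W_L$.

Let $R^j(M)$ be the sum of the spaces $i_L^MR(L)$ with $\rk(L)\le j$, so that $R^{-1}(M)=0$. We call the elements of $R^{\rk(M)-1}(M)$ \emph{induced}. We write $\overline R(M)$ for the quotient of $R(M)$ by the induced elements, and $\overline{Y}$ for the image of $Y\in R(M)$. This quotient is graded by cuspidal support, and hence by exponents.

Let $\Pi_2(M)$ be the set of essentially square-integrable irreducible representations of $M(F)$, and $\Pi_2^u(M)$ the subset of unitary ones. The set $\Pi_2(M)$ is linearly independent in $\overline R(M)$. Indeed, standard modules form a basis of $R(M)$, and an induced element is a combination of standard modules which are not essentially square-integrable. By Casselman's criterion, $r_M^G(\pi)$ is positive if $\pi\in\Pi_2(G)$ and $M\ne G$.

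The Aubert involution is $D=\sum_M(-1)^{\rk(M)}i_M^G\circ r_M^G$. Let $r_M^{G,-}$ be the Jacquet functor for the parabolic subgroup opposite to $P$. It is a Weyl conjugate of a standard Jacquet functor. By \cite[Th\'eor\`eme 1.7]{Aub95},
\begin{equation}\label{eqn Aubert}
D\circ i_M^G=i_M^G\circ D,\qquad r_M^G\circ D=D\circ r_M^{G,-}.
\end{equation}

\subsection{\texorpdfstring{$L$}{L}-parameters}

Fix a Frobenius element $\Fr\in W_F$ with $|\Fr|=q$. The infinitesimal parameter of $\phi\in\Phi(G)$ is $\lambda_\phi(w)=\phi(w,d_w)$. Let $(x,h,y)$ be the image under $d\phi$ of the standard $\mathfrak{sl}_2$-triple, and let $S_\phi$ be the centralizer of $\phi$ in $\wh G$. For $\lambda=\lambda_\phi$, we set
\[
H_\lambda=Z_{\wh G}(\lambda),\qquad V_\lambda=\{v\in\fg\mid \Ad\lambda(w)v=|w|v\text{ for all }w\in W_F\},
\]
and we write $\fh$ for the Lie algebra of $H_\lambda$. The reductive group $H_\lambda$ has finitely many orbits on $V_\lambda$, and they are cones. The map $\phi\mapsto x$ identifies the parameters having infinitesimal parameter $\lambda$ with these orbits, and $S_\phi$ is a Levi factor of the stabilizer of $x$ (see \cite{Vog93, CFMMX22}). We often write $\phi=(\lambda,x)$. For $\phi\in\Phi(M)$ and $z\in\wh A_M$, the twist $\phi_z$ is obtained by multiplying $\phi(\Fr)$ by $z$.

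A parameter is discrete if its image lies in no proper parabolic subgroup of ${}^LG$, or equivalently if $S_\phi^\circ=\wh A_G$. Let $\Phi_2(G)$ be the set of discrete parameters. Every parameter comes from a discrete parameter of a Levi subgroup $M$. This pair is unique up to $W$, and $\wh A_M$ is a maximal torus of $S_\phi$ (\cite[\S3]{Bor79}).

We may write $\phi(w,1)=|w|^{\nu}\phi_0(w)$, where $\phi_0$ is bounded and $\nu=\nu(\phi)$ is a real cocharacter of a torus of $S_\phi$. Then
\begin{equation}\label{eqn polar}
\lambda(w)=|w|^{\nu_\lambda}\phi_0(w),\qquad \nu_\lambda=\nu+h/2,
\end{equation}
and $\nu_\lambda$ and $\phi_0$ depend only on $\lambda$. An algebraic subgroup of ${}^LG$ contains $\lambda(W_F)$ if and only if it contains $\phi_0(W_F)$ and its Lie algebra contains $\nu_\lambda$.

\begin{lemma}\label{lemma slice}
Let $\Sigma=V_\lambda\cap\ker(\ad\,y)$ and $\fh_x=\fh\cap\ker(\ad\,x)$.
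\begin{enumerate}
\item We have $V_\lambda=[\fh,x]\oplus\Sigma$. The eigenvalues of $\nu$ are at least $1$ on $\Sigma$ and at most $0$ on $\fh_x$.
\item If $\phi$ is discrete, then the orbit of $x$ is open, the stabilizer of $x$ is $S_\phi$, and $\dim H_\lambda-\dim V_\lambda=\dim\wh A_G$. In particular, a discrete parameter is determined by its infinitesimal parameter.
\end{enumerate}
\end{lemma}

\begin{proof}
The decomposition follows from $\fg=[\fg,x]\oplus\ker(\ad\,y)$. By \eqref{eqn polar}, $\nu+h/2$ acts by $1$ on $V_\lambda$ and by $0$ on $\fh$. The eigenvalues of $h$ are nonpositive on $\ker(\ad\,y)$ and nonnegative on $\ker(\ad\,x)$. This gives (1). If $\phi$ is discrete, then $\nu$ is central. Hence $\Sigma=0$, and $h$ acts by $0$ on $\fh_x$, so that $\fh_x$ centralizes $\phi$. This gives (2).
\end{proof}

\subsection{Plancherel measures and the local Langlands correspondence}

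Fix Haar measures on the groups $M(F)$ which are compatible with conjugation by $W$. Let $\mathrm{pl}_M$ be the restriction to $\Pi_2^u(M)$ of the Plancherel measure of $M(F)$. Let $dz$ be the Haar probability measure on the maximal compact subgroup $\wh A_M^1$ of $\wh A_M$. For $\sigma\in\Pi_2^u(M)$, the pullback of $\mathrm{pl}_M$ along the finite covering $z\mapsto\sigma_z$ is $d(\sigma)\,dz$ for some $d(\sigma)>0$. This is our normalization of the formal degree. We extend it to $\Pi_2(M)$ by $d(\sigma_z)=d(\sigma)$.

\begin{thm}[Harish-Chandra, see \cite{Wal03}]\label{thm Plancherel}
For $f\in C_c^\infty(G(F))$,
\[
f(1)=\sum_{M}\frac{1}{|W(M)|}\int_{\Pi_2^u(M)}\tr\, (i_M^G\sigma)(f)\,\mu_M^G(\sigma)\,d\mathrm{pl}_M(\sigma),
\]
where $M$ runs over the Levi subgroups up to conjugacy and $W(M)=N_W(M)/W_M$. The function $\mu_M^G$ is invariant under $W(M)$ and $\wh A_G$. The function $z\mapsto\mu_M^G(\sigma_z)$ is rational, without poles on $\wh A_M^1$. Each Bernstein component of $G$ contains only finitely many $\wh A_G$-orbits in $\Pi_2(G)$.
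\end{thm}

We use this formula to normalize $\mu_M^G$. For a self-dual semisimple representation $U$ of $W_F$ with Artin conductor $a(U)$, put
\[
\gamma(U)=q^{a(U)/2}\prod_{\beta}\frac{1-\beta}{1-q^{-1}\beta},
\]
where $\beta$ runs, with multiplicity, over the eigenvalues of $\Fr$ on the inertia invariants of $U$. Let $\gamma^*(U)\in\BC^\times$ be the same product with every vanishing numerator and every vanishing denominator omitted. It is multiplicative in direct sums.

\begin{hyp}\label{hyp LLC}
For each Levi subgroup $M$ of $G$, including $G$, we are given a surjection $\sigma\mapsto\phi_\sigma$ from $\Pi_2(M)$ to $\Phi_2(M)$, with finite fibers $\Pi_\phi$, such that the following hold.
\begin{enumerate}
\item We have $\phi_{\sigma_z}=(\phi_\sigma)_z$, and $\phi_\sigma(W_F)$ is bounded if $\sigma$ is unitary.
\item We have $\phi_{w\sigma}=w\phi_\sigma$ whenever $w\in W$ and $wM$ is standard.
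\item If $\sigma$ has cuspidal support $(L,\rho)$, then $\phi_\sigma$ and $\phi_\rho$ have $\wh M$-conjugate infinitesimal parameters.
\item For a suitable choice of the Haar measures, whenever $L$ is maximal in $M$ and $\sigma\in\Pi_2(L)$, we have
\[
\mu_L^M(\sigma_z)=\gamma\big(\fm/\wh{\mathfrak l}\big)
\]
as rational functions of $z$, where $W_F$ acts through the infinitesimal parameter of $\phi_{\sigma_z}$.
\end{enumerate}
\end{hyp}

Condition (4) is Langlands' conjectural formula for the Plancherel measure as a product of two Artin $\gamma$-factors (\cite[Appendix II]{Lan76}; see also \cite{Sha90}). The hypothesis holds, for instance, for symplectic and split odd special orthogonal groups (\cite{Art13, Mou17}). It passes from $G$ to its Levi subgroups. We assume it from now on, except in \S\ref{sec residue}.

\begin{defn}\label{def Theta}
For $\phi=(\lambda,x)\in\Phi_2(G)$, let $W_F$ act on $\fg$ through $\lambda$ and put
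\[
d(\phi)=\frac{(-1)^{\dim V_\lambda}\gamma^*(\fg)}{|\pi_0(S_\phi)|},\qquad
\Theta_\phi=\frac{1}{d(\phi)}\sum_{\pi\in\Pi_\phi}d(\pi)\,\pi.
\]
If $\phi\in\Phi(G)$ comes from $\phi_M\in\Phi_2(M)$, put $\Theta_\phi=i_M^G(\Theta_{\phi_M})$.
\end{defn}

This is well defined by Condition (2).

\begin{rmk}
The numerator of $d(\phi)$ is the absolute value of the adjoint $\gamma$-factor at $0$. The conjecture of \cite{HII08} therefore predicts that, up to a constant independent of $\phi$, the coefficient of $\pi$ in $\Theta_\phi$ is the dimension of the representation of $\pi_0(S_\phi)$ attached to $\pi$. This is the usual form of the stable character. We make no use of that conjecture in the proofs.
\end{rmk}

\subsection{Jacquet modules of parameters}

Let $K(G)$ be the complex vector space with basis $\Phi(G)$. The inclusion ${}^LM\subseteq{}^LG$ gives a map $i_M^G:K(M)\to K(G)$. The linear maps $\Theta:K(M)\to R(M)$ commute with induction and with $W$ by construction.

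Let $\CP\cong\wh G/\wh P$ be the variety of $\wh G$-conjugates of ${}^LP$. For $\phi=(\lambda,x)$, we set
\[
\CP^\lambda=\{Q\in\CP\mid\lambda(W_F)\subseteq Q\},\qquad
\CP_\phi=\{Q\in\CP^\lambda\mid x\in\mathrm{Lie}\,Q\}.
\]
If $Q=g\,{}^LPg^{-1}\in\CP_\phi$, then the projection of $g^{-1}(\lambda,x)g$ to ${}^LM$ is a well-defined element $\phi_Q\in\Phi(M)$. The Zariski closure of $\lambda(W_F)$ is reductive, so the orbits of $H_\lambda$ on $\CP^\lambda$ are open and finite in number. Hence $Q\mapsto\phi_Q$ takes finitely many values, and its fibers $\CP_{\phi,\phi'}$ are locally closed. We define $r_M^G:K(G)\to K(M)$ by
\[
r_M^G(\phi)=\sum_{\phi'\in\Phi(M)}\chi(\CP_{\phi,\phi'})\,\phi'.
\]
We define $r_M^{G,-}$ in the same way from the parabolic subgroup opposite to ${}^LP$. Theorem \ref{thm main intro} now takes the following form.

\begin{thm}\label{thm main}
For every Levi subgroup $M$, we have $r_M^G\circ\Theta=\Theta\circ r_M^G$.
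\end{thm}

The transpose of $r_M^G$ is the analogue, for constructible functions, of Lusztig's induction on graded Lie algebras (\cite{Lus95b}). It has the following formal properties.

\begin{lemma}\label{lemma formal}
The maps $r_M^G$ on the spaces $K(\cdot)$ are transitive and satisfy \eqref{eqn geometric lemma}. If $\phi$ is discrete, $M\ne G$, and $\CP_{\phi,\phi'}\ne\emptyset$, then $\Theta_{\phi'}$ is positive.
\end{lemma}

\begin{proof}
Let $L\subseteq M$. The variety $\CP_\phi$ for $L$ maps to the one for $M$. Its fiber over $Q$ is the variety attached to $\phi_Q$ and $L\subseteq M$. Transitivity follows by integrating Euler characteristics along the fibers.

Let $\phi\in\Phi(L)$, with $L$ arbitrary. The torus $\wh A_L$ preserves each $\CP_{\phi,\phi'}$, so we may compute Euler characteristics on its fixed points. The fixed locus in $\wh G/\wh P$ is the disjoint union of the varieties $\wh Lw^{-1}\wh P/\wh P$, indexed by shortest double coset representatives $w$ in the Weyl group of $\wh G$. Such a variety can meet $\CP^\lambda$ only if $\Gamma$ fixes $w$. In that case, it is the flag variety of $\wh L$ attached to $L\cap w^{-1}M$, and it contributes the term of \eqref{eqn geometric lemma} indexed by $w$.

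Finally, let $\phi$ be discrete and let $Q\in\CP_{\phi,\phi'}$ have nilradical $\mathfrak u$. Since $\nu(\phi)$ is central, \eqref{eqn polar} shows that $h\in\mathrm{Lie}\,Q$. The line $\bigwedge^{\dim\mathfrak u}\mathfrak u\subseteq\bigwedge\fg$ is stable under $h$ and killed by $x$, so its weight is nonnegative. If the weight were $0$, then $y$ would normalize $\mathfrak u$, and $\phi$ would factor through $Q$. Thus $\tr(\ad\,\nu_\lambda\,|\,\mathfrak u)>0$. The $\mathfrak{sl}_2$ of $\phi'$ acts on $\fn$ with trace $0$, so this trace equals $\tr(\ad\,\nu(\phi')\,|\,\fn)$. By Hypothesis \ref{hyp LLC}(1), the exponent of every constituent of $\Theta_{\phi'}$ is the projection of $\nu(\phi')$ to the center of $\fm$, which has the same trace on $\fn$.
\end{proof}

\subsection{Reduction to maximal Levi subgroups}

The next lemma is implicit in \cite[\S5]{BDK86}.

\begin{lemma}\label{lemma filtration}
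Let $Y\in R^j(G)$.
\begin{enumerate}
\item If $L$ and $wL$ are standard of rank $j$, then $\overline{r^G_{wL}Y}=w\,\overline{r^G_LY}$.
\item If $\overline{r^G_LY}=0$ for every $L$ of rank $j$, then $Y\in R^{j-1}(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\rk(L')\le j=\rk(L)$. By \eqref{eqn geometric lemma}, the image of $r_L^Gi_{L'}^G\sigma$ in $\overline R(L)$ is the sum of the $w\overline\sigma$ over those $w\in W/W_{L'}$ with $wL'=L$. This gives (1). Let $n_L$ be the number of $w\in W/W_L$ for which $wL$ is standard. The same formula shows that
\[
Y\equiv\sum_{\rk(L)=j}n_L^{-1}\,i_L^Gr_L^GY\pmod{R^{j-1}(G)},
\]
which gives (2).
\end{proof}

\begin{lemma}\label{lemma rigidity}
Let $Y_M\in R(M)$, for $M\ne G$, be positive elements such that $r_L^MY_M=Y_L$ for $L\subseteq M$. Assume that one of the following holds.
\begin{enumerate}
\item $Y_M$ is induced for every maximal $M$.
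\item There is an induced element $Y\in R(G)$ with $r_M^GY=Y_M$ for all $M\neq G$.
\end{enumerate}
Then every $Y_M$ is $0$. In Case (2), we also have $Y=0$.
\end{lemma}

\begin{proof}
For $L\ne G$, let $w_L$ be the product of the longest elements of $W$ and $W_L$. Then $w_LL$ is standard, and $w_L$ carries positive exponents of $L$ to negatives of positive exponents of $w_LL$. Therefore,
\begin{equation}\label{eqn opposite}
\overline{Y}_{w_LL}=w_L\overline{Y}_L\quad\Longrightarrow\quad\overline{Y}_L=0.
\end{equation}

In Case (2), suppose that $Y\in R^j(G)$ with $0\le j<\rk(G)$. Lemma \ref{lemma filtration} and \eqref{eqn opposite} give $Y\in R^{j-1}(G)$. Hence $Y=0$.

In Case (1), suppose that the family is not zero. By Lemma \ref{lemma filtration}(2), applied in the proper Levi subgroups, some $\overline{Y}_L$ is nonzero. Let $j$ be the largest rank for which this happens. Then $j\le\rk(G)-2$. Every $M$ of rank $j+1$ is thus a proper Levi subgroup, and $Y_M\in R^j(M)$. By Lemma \ref{lemma filtration}(1), applied in $M$,
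\[
\overline{Y}_{wL}=w\overline{Y}_L
\]
whenever $w\in W_M$ and $L,wL\subseteq M$ are standard of rank $j$. Every conjugation between standard Levi subgroups of rank $j$ is a composite of conjugations of this kind, namely of elementary symmetries (\cite[I.1.7--I.1.8]{MW95}). The displayed identity therefore holds for $w=w_L$. By \eqref{eqn opposite}, this contradicts the choice of $j$.
\end{proof}

\begin{cor}\label{cor reduction}
Suppose that Theorem \ref{thm main} holds for the proper Levi subgroups of $G$. Suppose also that
\begin{equation}\label{eqn elliptic identity}
\overline{r_M^G\Theta_\phi}=\sum_{\phi'\in\Phi_2(M)}\chi(\CP_{\phi,\phi'})\,\overline{\Theta}_{\phi'}
\end{equation}
for every $\phi\in\Phi_2(G)$ and every maximal $M$. Then Theorem \ref{thm main} holds for $G$.
\end{cor}

\begin{proof}
If $\phi$ is not discrete, it comes from a proper Levi subgroup. The theorem for $\phi$ then follows from \eqref{eqn geometric lemma}, which holds for both $R$ and $K$. If $\phi$ is discrete, put $Y_M=r_M^G\Theta_\phi-\Theta_{r_M^G\phi}$. We have $r_L^MY_M=Y_L$ by transitivity and the theorem for $M$. Each $Y_M$ is positive by Casselman's criterion and Lemma \ref{lemma formal}. Since $\Theta_{\phi'}$ is induced when $\phi'$ is not discrete, \eqref{eqn elliptic identity} says that $Y_M$ is induced for maximal $M$. Lemma \ref{lemma rigidity}(1) now applies.
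\end{proof}

\section{Residues of the Plancherel measure}\label{sec residue}

In this section, we compute the left-hand side of \eqref{eqn elliptic identity} by harmonic analysis. Let $M$ be a maximal Levi subgroup. There is a unique isomorphism $\xi:\wh A_M/\wh A_G\to\BC^\times$ such that $\wh A_M$ acts on $\fn$ by positive powers of $\xi$. For $\tau\in\Pi_2(M)$, we define a rational function of one variable by $\mu(\tau,\xi(z))=\mu_M^G(\tau_z)$.

For a cuspidal support $\mathfrak c$ of $M$, we write $Y_{\mathfrak c}$ for the corresponding component of $Y\in R(M)$, and $\Pi_2(M)_{\mathfrak c}$ for the set of members of $\Pi_2(M)$ with cuspidal support $\mathfrak c$.

\begin{thm}\label{thm residue}
Suppose that the representations with cuspidal support $\mathfrak c$ have positive exponent. Then, in $\overline R(M)$,
\[
\sum_{\pi\in\Pi_2(G)}d(\pi)\,\overline{(r_M^G\pi)_{\mathfrak c}}
=\sum_{\tau\in\Pi_2(M)_{\mathfrak c}}d(\tau)\Big(\Res_{t=1}\mu(\tau,t)\Big)\,\overline\tau .
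\]
\end{thm}

Both sums are finite, since only finitely many irreducible representations have a given cuspidal support. We obtain test functions from the trace Paley--Wiener theorem.

\begin{thm}[{\cite{BDK86}}]\label{thm PW}
Let $\Lambda$ be a linear form on $R(M)$ which is supported on finitely many Bernstein components. Suppose that $z\mapsto\Lambda(i_L^M\sigma_z)$ is a regular function on $\wh A_L$ for every $L\subseteq M$ and every irreducible $\sigma$. Then there is $f\in C_c^\infty(M(F))$ with $\Lambda(\sigma)=\tr\,\sigma(f)$ for all $\sigma\in R(M)$.
\end{thm}

Fix an $F$-point $a$ of the split center of $M$ which lies in the derived group of $G$ and strictly contracts $N(F)$. For $f\in C_c^\infty(M(F))$, put $f_k(m)=f(a^{-k}m)$. The following is a form of Casselman's theorem on characters and Jacquet modules (\cite{Cas77}).

\begin{lemma}\label{lemma Casselman}
For every sufficiently large $k$, there is $f_k^G\in C_c^\infty(G(F))$ such that $f_k^G(1)=0$ and $\tr\,\pi(f_k^G)=\tr\,(r_M^G\pi)(f_k)$ for all $\pi\in R(G)$.
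\end{lemma}

\begin{proof}
Choose a compact open subgroup $J$ with an Iwahori factorization $J=J_NJ_MJ_{N^-}$ such that $f$ is bi-invariant under $J_M$. Let $e_J$ be its idempotent. Call $m\in M(F)$ dominant if $mJ_Nm^{-1}\subseteq J_N$ and $m^{-1}J_{N^-}m\subseteq J_{N^-}$, and put $T_m=e_J\,m\,e_J$. Let $b$ be a positive power of $a$ which is dominant. For large $k$, every element of the support of $f_k$ has the form $mb$ with $m$ dominant.

Let $\pi$ be irreducible and let $m$ be dominant. The Iwahori factorization gives $T_{mb}=T_mT_b=T_bT_m$. It also shows that the map $\pi^J\to(\pi_N)^{J_M}$, which is surjective by Jacquet's lemma, intertwines $T_m$ with $e_{J_M}m\,e_{J_M}$. The operator $T_b$ is nilpotent on the kernel of this map, and so the same is true of $T_{mb}$. Hence
\[
f_k^G=\int_{M(F)}\delta_P(m)^{-1/2}f_k(m)\,T_m\,dm
\]
has the required traces. For large $k$, its support does not meet $J$.
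\end{proof}

\begin{proof}[Proof of Theorem \ref{thm residue}]
Let $\ell$ be a linear form on $R(M)$ which vanishes on induced elements and factors through $Y\mapsto Y_{\mathfrak c}$. It suffices to check the identity after applying each such $\ell$. For $k\in\mathbb Z$, define
\[
\Lambda_k(Y)=\sum_{z\in\wh A_M}\xi(z)^{-k}\,\ell(Y_{z^{-1}}).
\]
The sum is finite. The form $\Lambda_k$ vanishes on induced elements and satisfies $\Lambda_k(Y_z)=\xi(z)^{-k}\Lambda_k(Y)$. By Theorem \ref{thm PW}, it is the trace of a test function.

The unramified character attached to $z$ takes the value $\xi(z)^{-e}$ at $a$, for some integer $e>0$. Translating by $a$ a test function for $\Lambda_k$ thus gives a test function for a nonzero multiple of $\Lambda_{k+e}$. Apply Lemma \ref{lemma Casselman} to test functions for $\Lambda_0,\dots,\Lambda_{e-1}$. We find that, for every large $k$, the form $\Lambda_k\circ r_M^G$ is the trace of a function on $G(F)$ which vanishes at $1$.

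Insert this function in Theorem \ref{thm Plancherel}. By \eqref{eqn geometric lemma}, only $G$ and the class of $M$ contribute, and $\Lambda_k(r_M^Gi_M^G\sigma)=\sum_{w\in W(M)}\Lambda_k(w\sigma)$. We obtain
\begin{equation}\label{eqn two terms}
\int_{\Pi_2^u(G)}\Lambda_k(r_M^G\pi)\,d\mathrm{pl}_G(\pi)
+\int_{\Pi_2^u(M)}\Lambda_k(\sigma)\mu_M^G(\sigma)\,d\mathrm{pl}_M(\sigma)=0.
\end{equation}

The $\wh A_G^1$-orbit of $\pi$ has measure $d(\pi)/|\mathrm{Stab}(\pi)|$, and the first integrand is constant on it. The first integral is therefore $\sum_{t\in\BC^\times}c(t)t^{-k}$, where $c$ is the finitely supported function
\[
c(\xi(z))=\sum_{\pi\in\Pi_2(G)}d(\pi)\,\ell\big((r_M^G\pi)_{z^{-1}}\big).
\]
Unfolding in the same way, with $\tau=\sigma_{z^{-1}}$, shows that the second integral is
\[
\frac{1}{2\pi i}\oint_{|t|=t_0}t^{-k-1}g(t)\,dt,\qquad
g(t)=\sum_{\tau\in\Pi_2(M)_{\mathfrak c}}d(\tau)\ell(\tau)\mu(\tau,t).
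\]
Here $t_0=\xi(q^{-\nu})$, where $\nu$ is the exponent attached to $\mathfrak c$. Since $\nu$ is positive, $t_0<1$. For large $k$, we may move the contour to infinity, and \eqref{eqn two terms} becomes
\[
\sum_{s\in\BC^\times}c(s)s^{-k}=\sum_{|s|>t_0}\Res_{t=s}\ t^{-k-1}g(t).
\]
The sequences $k\mapsto k^js^{-k}$, restricted to large $k$, are linearly independent. Hence $g$ has at most a simple pole at $1$, with residue $c(1)$. This is the desired identity.
\end{proof}

\section{Euler characteristics and proof of Theorem \ref{thm main}}\label{sec Euler}

By Corollary \ref{cor reduction} and Theorem \ref{thm residue}, it remains to compare $\chi(\CP_{\phi,\phi'})$ with a residue when $\phi$ and $\phi'$ are discrete and $M$ is maximal. Throughout this section, $\phi=(\lambda,x)$ is discrete. We write $H=H_\lambda$ and $V=V_\lambda$, and we let $O\subseteq V$ be the open orbit.

\subsection{The characteristic class of the open orbit}

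Let a reductive group $B$ act on a smooth quasi-projective variety $X$. To an invariant constructible function $\alpha:X\to\mathbb Q$, Ohmoto attaches an equivariant Chern--Schwartz--MacPherson class $\csm(\alpha)$ in the completion of $H_B^*(X,\mathbb Q)$. It has the following properties (\cite{Ohm06}; see also \cite[\S2]{FR18}).
\begin{enumerate}
\item[(a)] It is linear in $\alpha$, and it commutes with proper pushforward and with restriction to reductive subgroups. Also, $\csm(1_X)=c(TX)$.
\item[(b)] The class $\csm(\alpha)/c(TX)$ commutes with smooth pullback.
\item[(c)] For the trivial action, it is the usual class. In that case, if $X$ is projective, then $\int_X\csm(\alpha)=\int_X\alpha\,d\chi$.
\end{enumerate}

If $\BC^\times$ acts with finite stabilizers on $Z$, we let $\chi^{\mathrm{orb}}(Z)$ be the Euler characteristic of $Z/\BC^\times$, with each orbit weighted by the inverse of the order of its stabilizer. We write $H^*_{\BC^\times}(\mathrm{pt},\mathbb Q)=\mathbb Q[u]$.

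\begin{lemma}\label{lemma cone}
Let $\BC^\times$ act on $\Sigma=\BC^n$ with positive weights $j_1,\dots,j_n$, where $n\ge1$. Let $Z\subseteq\Sigma\setminus\{0\}$ be invariant and constructible. Then $\csm(1_Z)$ is a polynomial in $u$ of degree less than $n$, and its coefficient of $u^{n-1}$ is $j_1\cdots j_n\,\chi^{\mathrm{orb}}(Z)$.
\end{lemma}

\begin{proof}
Let $p:\mathcal L\to\mathbb P^{n-1}$ be the tautological line bundle, with $\BC^\times$ scaling the fibers, and let $s$ be its zero section. Let $f:\mathcal L\to\Sigma$ be the blow-down followed by $(v_i)\mapsto(v_i^{j_i})$. It is proper and equivariant. Define a function on $\mathbb P^{n-1}$ by
\[
\beta([v])=1_Z(f(v))\,/\,|f^{-1}(f(v))|.
\]
Then $1_Z=f_*(p^*\beta-s_*\beta)$. If $z\in Z$ has a stabilizer of order $k$, then exactly $|f^{-1}(z)|/k$ points of $\mathbb P^{n-1}$ lie over its orbit. Hence $\int\beta\,d\chi=\chi^{\mathrm{orb}}(Z)$.

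Let $\zeta$ be the hyperplane class. By (a) and (b),
\[
\csm(p^*\beta)=(1+u-\zeta)\,p^*\csm(\beta),\qquad \csm(s_*\beta)=(u-\zeta)\,p^*\csm(\beta).
\]
Thus $\csm(1_Z)=f_*p^*\csm(\beta)$. The localization formula gives
\[
\csm(1_Z)=j_1\cdots j_n\,u^n\int_{\mathbb P^{n-1}}\frac{\csm(\beta)}{u-\zeta},
\]
and we conclude by expanding in $\zeta/u$ and using (c).
\end{proof}

Let $x'\in V\setminus O$, and let $\Sigma\neq0$ be its slice from Lemma \ref{lemma slice}. Let $T$ be a maximal torus of the centralizer of the corresponding parameter, chosen so that the exponent $\nu$ of that parameter is a real cocharacter of $T$. Then $T$ is a maximal torus of the stabilizer of $x'$, and it preserves $\Sigma$. By Lemma \ref{lemma slice}(1), the real cocharacters of $T$ with positive weights on $\Sigma$ form a nonempty open cone. In particular, $\dim T>\dim\wh A_G$. Put
\[
O_\Sigma=\{s\in\Sigma\mid x'+s\in O\}.
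\]
The map $H^\circ\times\Sigma\to V$, $(g,s)\mapsto g(x'+s)$, is $T$-equivariant when $T$ acts on $H^\circ$ by conjugation. It is smooth along $s=0$, and hence everywhere because $T$ contracts $\Sigma$. Apply (b) to this map and to the projection to $\Sigma$, and restrict to the point $(1,0)$. This gives
\begin{equation}\label{eqn slice formula}
\csm(1_O)|_T=c(\fh/\fh_{x'})\,\csm(1_{O_\Sigma}).
\end{equation}

\begin{prop}\label{prop csm}
In $H^\circ$-equivariant cohomology, $\csm(1_O)=c(\fh)$. Consequently, $\csm(1_{O_\Sigma})=c(\fh_{x'})$ in $T$-equivariant cohomology.
\end{prop}

\begin{proof}
We follow the interpolation argument of \cite[\S2]{FR18}. Put $\delta=\csm(1_O)-c(\fh)$. The tangent bundle of $O$ is the quotient of $\fh$ by the trivial representation $\mathrm{Lie}\,\wh A_G$, so $\delta$ vanishes on $O$. Suppose that $\delta$ vanishes on an open union $U$ of $H^\circ$-orbits, and let $C=H^\circ x'$ be open in $V\setminus U$. Since there are finitely many orbits, it suffices to show that $\delta$ vanishes on $U\cup C$.

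By the Gysin sequence, the restriction of $\delta$ to $U\cup C$ is the pushforward of a class $\beta$ on $C$. The equivariant cohomology of $C$ injects into $H_T^*(\mathrm{pt},\mathbb Q)$. There, by \eqref{eqn slice formula},
\[
\beta\cdot e(\Sigma)=c(\fh/\fh_{x'})\,\delta',\qquad \delta'=\csm(1_{O_\Sigma})-c(\fh_{x'}),
\]
where the Euler class $e(\Sigma)$ is nonzero and homogeneous of degree $n=\dim\Sigma$. Hence $\delta'$ has no term of degree less than $n$.

On the other hand, Lemma \ref{lemma cone} applies to a Zariski dense set of cocharacters of $T$. It shows that $\csm(1_{O_\Sigma})$ has degree less than $n$. By Lemma \ref{lemma slice}(2), $\dim\fh_{x'}=n+\dim\wh A_G$. The zero weight occurs in $\fh_{x'}$ at least $\dim T>\dim\wh A_G$ times, so $c(\fh_{x'})$ also has degree less than $n$. Therefore $\delta'=0$, and so $\beta=0$. The second assertion follows from \eqref{eqn slice formula}.
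\end{proof}

\subsection{A product formula}

Let $M$ be maximal. Suppose that $\lambda$ takes values in ${}^LM$ and that $\phi'=(\lambda,x')$ is a discrete parameter of $M$. Put $H_M=H\cap\wh M$, with Lie algebra $\fh_M$, and $V_M=V\cap\fm$. The group $S_{\phi'}$ is taken in $\wh M$. For a representation $E=\bigoplus_i\xi^{j_i}$ of $\wh A_M$, we write $[E]=\prod_ij_i$. The spaces $\fh/\fh_M$ and $V/V_M$ have no zero weight, and Lemma \ref{lemma slice}(2) for $G$ and for $M$ gives
\begin{equation}\label{eqn dimension}
\dim V/V_M=\dim\fh/\fh_M+1.
\end{equation}

\begin{prop}\label{prop Euler}
If $\nu(\phi')$ is positive, then
\[
\chi(\CP_{\phi,\phi'})=\frac{|\pi_0(S_\phi)|}{|\pi_0(S_{\phi'})|}\cdot\frac{[\fh/\fh_M]}{[V/V_M]}.
\]
\end{prop}

\begin{proof}
We view $\phi'$ as a parameter of $G$, with slice $\Sigma$ and torus $T=\wh A_M$. Put $H_N=H\cap\wh N$ and $V_N=V\cap\fn$, and let $O_M=H_Mx'$. Since $\nu(\phi')$ is positive, Lemma \ref{lemma slice}(1) gives $\Sigma\subseteq V_N$ and $\fh_{x'}\cap\fn=0$. Hence the map
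\[
H_N\times\Sigma\to x'+V_N,\qquad (g,s)\mapsto g(x'+s),
\]
has invertible differential at $(1,0)$. It is an equivariant map between affine spaces on which a cocharacter of $\wh A_M$ acts with positive weights, so it is an isomorphism. The stabilizer of $x'$ in $H_M$ is $S_{\phi'}$. It follows that
\begin{equation}\label{eqn attracting}
(H\cap\wh P)\times^{S_{\phi'}}(x'+\Sigma)\cong O_M+V_N.
\end{equation}

A conjugate of $\lambda$ with values in ${}^LP$ is $\wh N$-conjugate to its projection to ${}^LM$. Every point of $\CP_{\phi,\phi'}$ therefore lies in the $H$-orbit of ${}^LP$, and
\[
\CP_{\phi,\phi'}=\{g\in H\mid g^{-1}x\in O_M+V_N\}/(H\cap\wh P).
\]
Let $Z=\{(g,s)\in H\times\Sigma\mid g(x'+s)=x\}$. The group $S_\phi$ acts freely on $Z$ on the left, with quotient $O_\Sigma$. The group $S_{\phi'}$ acts freely on the right, and by \eqref{eqn attracting} its quotient is $\CP_{\phi,\phi'}$. We compute the Euler characteristic of $Z/\wh A_M$ in two ways. This variety is a covering of $\CP_{\phi,\phi'}$ of degree $|\pi_0(S_{\phi'})|$. Its fiber over the orbit of $s\in O_\Sigma$ under $\wh A_M/\wh A_G=\BC^\times$ has $|\pi_0(S_\phi)|/k$ points, where $k$ is the order of the stabilizer of $s$. Thus
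\begin{equation}\label{eqn two ways}
|\pi_0(S_{\phi'})|\,\chi(\CP_{\phi,\phi'})=|\pi_0(S_\phi)|\,\chi^{\mathrm{orb}}(O_\Sigma).
\end{equation}

Write $\fh_{x'}=\mathrm{Lie}\,\wh A_M\oplus E$ as a representation of $\wh A_M$. Bracketing with $x'$ gives an exact sequence
\[
0\to E\to\fh/\fh_M\to V/V_M\to\Sigma\to0.
\]
By \eqref{eqn dimension}, $\dim E=\dim\Sigma-1$. Restrict Proposition \ref{prop csm} to a cocharacter of $\wh A_M$ which is a section of $\xi$, and compare the coefficients of $u^{\dim E}$ using Lemma \ref{lemma cone}. We get
\[
\chi^{\mathrm{orb}}(O_\Sigma)=\frac{[E]}{[\Sigma]}=\frac{[\fh/\fh_M]}{[V/V_M]}.
\]
Together with \eqref{eqn two ways}, this proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm main}}

We argue by induction on $\rk(G)$. There is nothing to prove in rank $0$. By Corollary \ref{cor reduction}, we only have to verify \eqref{eqn elliptic identity} for a discrete $\phi$ and a maximal $M$.

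Let $\Phi^+$ be the set of $\phi'\in\Phi_2(M)$ such that $\nu(\phi')$ is positive and $\lambda_{\phi'}$ is $\wh G$-conjugate to $\lambda$. By Lemma \ref{lemma formal}, only these $\phi'$ contribute to the right-hand side of \eqref{eqn elliptic identity}. By Hypothesis \ref{hyp LLC}(4), the residue of $\mu(\tau,t)$ at $1$ has the same value $\varrho(\phi')$ for all $\tau\in\Pi_{\phi'}$.

By Hypothesis \ref{hyp LLC}(3) and Lemma \ref{lemma slice}(2), a member of $\Pi_2(G)$ lies in $\Pi_\phi$ exactly when the infinitesimal parameter of its cuspidal support is $\wh G$-conjugate to $\lambda$. Sum Theorem \ref{thm residue} over the cuspidal supports of $M$ which have this property and have positive exponent. The other exponents do not occur in $r_M^G\Theta_\phi$, by Casselman's criterion. We find that
\begin{equation}\label{eqn packet residue}
d(\phi)\,\overline{r_M^G\Theta_\phi}=\sum_{\phi'\in\Phi^+}d(\phi')\varrho(\phi')\,\overline\Theta_{\phi'}.
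\end{equation}

Fix $\phi'\in\Phi^+$ and conjugate $\phi$ so that $\lambda=\lambda_{\phi'}$. Twisting by $z$ multiplies the Frobenius eigenvalues on the $\xi^j$-eigenspace of $\fg/\fm$ by $t^j$, where $t=\xi(z)$. The factors of $\gamma(\fg/\fm)$ which vanish at $t=1$ are therefore the numerators $1-t^j$ for the weights $j$ of $\fh/\fh_M$ and the denominators $1-t^j$ for the weights $j$ of $V/V_M$. By \eqref{eqn dimension},
\[
\varrho(\phi')=-\gamma^*(\fg/\fm)\,\frac{[\fh/\fh_M]}{[V/V_M]}.
\]
We have $\gamma^*(\fg)=\gamma^*(\fm)\gamma^*(\fg/\fm)$. Also, $\dim\fh/\fh_M$ is even because $\fh_M$ is a Levi subalgebra of $\fh$, and so $\dim V/V_M$ is odd. Definition \ref{def Theta} and Proposition \ref{prop Euler} now give
\[
\frac{d(\phi')\varrho(\phi')}{d(\phi)}
=\frac{|\pi_0(S_\phi)|}{|\pi_0(S_{\phi'})|}\cdot\frac{[\fh/\fh_M]}{[V/V_M]}
=\chi(\CP_{\phi,\phi'}).
\]
Thus \eqref{eqn packet residue} is \eqref{eqn elliptic identity}, and Theorem \ref{thm main} is proved. \qed

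We will need the following consequence (compare \cite{Hei06}).

\begin{cor}\label{cor noncuspidal}
If $\phi$ is discrete and $V\ne0$, then $r_M^G\Theta_\phi\ne0$ for some maximal $M$.
\end{cor}

\begin{proof}
The orbit $O\cong H/S_\phi$ is affine and does not contain $0$. Its complement is thus a hypersurface, and contains an orbit of codimension $1$. The stabilizer of a point of this orbit has dimension $\dim\wh A_G+1$, and we have seen that it contains a torus larger than $\wh A_G$. The corresponding parameter therefore comes from a discrete parameter $\phi'$ of a maximal Levi subgroup. Its exponent is not central, by Lemma \ref{lemma slice}(1), so it is positive after conjugation by $W$. Proposition \ref{prop Euler} gives $\chi(\CP_{\phi,\phi'})\ne0$. As $\Pi_2(M)$ is linearly independent in $\overline R(M)$, the right-hand side of \eqref{eqn elliptic identity} is nonzero.
\end{proof}

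\section{The Fourier transform and Hiraga's conjecture}\label{sec Fourier}

\subsection{The Fourier transform}

Let $\lambda$ be any infinitesimal parameter. The Killing form identifies the dual of $V_\lambda$ with
\[
V_\lambda^*=\{v\in\fg\mid\Ad\lambda(w)v=|w|^{-1}v\text{ for all }w\in W_F\}.
\]
For a conic constructible function $f$ on $V_\lambda$ and $v^*\in V_\lambda^*$, put
\[
\wh f(v^*)=\int_{\langle v,v^*\rangle=0}f\,d\chi-\int_{\langle v,v^*\rangle=1}f\,d\chi .
\]
This is the effect of the Fourier--Sato transform on Euler characteristics of stalks. If $f$ is $H_\lambda$-invariant, then so is $\wh f$. In that case, $\wh f$ does not change if the form is rescaled on each $\Gamma$-simple factor of $\fg$, because $H_\lambda$ contains the corresponding homotheties of $V_\lambda$.

With the notation of \eqref{eqn polar}, the groups $\phi_0(W_F)$ and $\exp(i\R\nu_\lambda)$ generate a relatively compact subgroup of ${}^LG$. Choose a maximal compact subgroup of $\wh G$ normalized by them, and let $\vartheta$ be its antiholomorphic Cartan involution. Any two choices are conjugate under $H_\lambda$. We have $\vartheta\nu_\lambda\equiv-\nu_\lambda$ modulo the center. Hence $\vartheta$ preserves $H_\lambda$ and exchanges $V_\lambda$ with $V_\lambda^*$. The resulting bijection on orbits does not depend on the choice.

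The span $K_\lambda\subseteq K(G)$ of the parameters $(\lambda,x)$ is dual to the space of $H_\lambda$-invariant functions on $V_\lambda$, through $\langle f,(\lambda,x)\rangle=f(x)$. We define $\CF:K_\lambda\to K_\lambda$ by
\[
\langle f,\CF(\lambda,x)\rangle=\wh f(\vartheta x).
\]

\begin{lemma}\label{lemma Fourier}
We have $\CF\circ i_M^G=i_M^G\circ\CF$ and $r_M^G\circ\CF=\CF\circ r_M^{G,-}$.
\end{lemma}

\begin{proof}
Suppose that $(\lambda,x)\in\Phi(M)$. We may choose the maximal compact subgroup so that it contains $\wh A_M^1$. Then $\vartheta$ preserves $\fm$, and $\wh A_M$ fixes $\vartheta x$. The two integrals defining $\wh f(\vartheta x)$ may thus be computed on the fixed points of $\wh A_M$, that is, on $V_\lambda\cap\fm$. This is the first identity.

Now let $\phi=(\lambda,x)\in\Phi(G)$ and let $f$ be a function on $\Phi(M)$. For $Q\in\CP^\lambda$ and $v\in V_\lambda$, put $f_Q(v)=f((\lambda,v)_Q)$ if $v\in\mathrm{Lie}\,Q$, and $f_Q(v)=0$ otherwise. By Fubini's theorem for Euler characteristics,
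\[
\langle f,r_M^G\CF\phi\rangle=\int_{\CP^\lambda}\wh{f_Q}(\vartheta x)\,d\chi(Q).
\]
Let $\vartheta Q$ be the normalizer in ${}^LG$ of $\vartheta(Q^\circ)$. It is opposite to $Q$ and contains $\lambda(W_F)$. The common Levi subgroup $Q\cap\vartheta Q$ gives a decomposition $V_\lambda=V_-\oplus V_0\oplus V_+$ in which
\[
f_Q=1_{\{0\}}\otimes f_0\otimes1_{V_+},\qquad\text{and hence}\qquad
\wh{f_Q}=1_{V_-^*}\otimes\wh{f_0}\otimes1_{\{0\}}.
\]
We have $V_-^*\oplus V_0^*=V_\lambda^*\cap\mathrm{Lie}\,Q$. Thus $\wh{f_Q}(\vartheta x)$ vanishes unless $x\in\mathrm{Lie}\,\vartheta Q$, and in that case it equals $\langle f,\CF\phi_{\vartheta Q}\rangle$. The map $Q\mapsto\vartheta Q$ is a homeomorphism from $\CP^\lambda$ to the analogous variety for the opposite parabolic subgroup. The integral therefore equals $\langle f,\CF r_M^{G,-}\phi\rangle$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm Fourier intro} and \ref{thm Hiraga intro}}

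\begin{proof}[Proof of Theorem \ref{thm Fourier intro}]
We use induction on $\rk(G)$. Note that $\epsilon_\lambda$ may be computed in any Levi subgroup through which $\lambda$ factors. If $\phi$ is not discrete, then the claim follows from \eqref{eqn Aubert}, Lemma \ref{lemma Fourier}, and the induction hypothesis.

Suppose that $\phi$ is discrete and $V_\lambda=0$. Then $\lambda$ factors through no proper parabolic subgroup. By Theorem \ref{thm main}, all proper Jacquet modules of $\Theta_\phi$ vanish. Hence $D\Theta_\phi=(-1)^{\rk(G)}\Theta_\phi=\epsilon_\lambda\Theta_\phi$, while $\CF\phi=\phi$.

Finally, suppose that $\phi$ is discrete and $V_\lambda\ne0$. Put $X=D\Theta_\phi-\epsilon_\lambda\Theta_{\CF\phi}$. Theorem \ref{thm main} holds for $r_M^{G,-}$ as well, by Weyl conjugation. Together with \eqref{eqn Aubert}, Lemma \ref{lemma Fourier}, and the induction hypothesis, it gives $r_M^GX=0$ for all $M\neq G$. Since $\phi$ is the only discrete parameter in $K_\lambda$, we may write $X=c\,\Theta_\phi+Y$ with $c\in\BC$ and $Y$ induced. Then $r_M^GY=-c\,r_M^G\Theta_\phi$ is positive for all $M\ne G$, so $Y=0$ by Lemma \ref{lemma rigidity}(2). Corollary \ref{cor noncuspidal} now forces $c=0$.
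\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Hiraga intro}]
For an orbit $C\subseteq V_\lambda$, let $C^*\subseteq V_\lambda^*$ be the orbit which is dense in the image of the conormal bundle of $C$. Put $\wh C=\vartheta(C^*)$. By biduality, $C\mapsto\wh C$ is an involution, and we write $\phi\mapsto\wh\phi$ for the corresponding involution of parameters.

The function $(-1)^{\dim C}\Eu_{\overline C}$ has as its characteristic cycle the closure of the conormal bundle of $C$. The transform $f\mapsto(-1)^{\dim V_\lambda}\wh f$ preserves characteristic cycles, under the identification of the cotangent bundles of $V_\lambda$ and $V_\lambda^*$ (\cite{Bry86}). Euler obstructions are preserved by the antilinear isomorphism $\vartheta$. Hence the transpose of $\CF$ sends $\Eu_\phi$ to $(-1)^{\dim V_\lambda+\dim C+\dim\wh C}\Eu_{\wh\phi}$, where $C$ is the orbit of $\phi$. By \eqref{eqn eta}, the $\eta_\phi$ are the images under $\Theta$ of the basis of $K_\lambda$ dual to the $\Eu_\phi$. Theorem \ref{thm Fourier intro} therefore gives, for every $\phi\in\Phi(G)$,
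\[
D(\eta_\phi)=\epsilon_\lambda(-1)^{\dim V_\lambda+\dim C+\dim\wh C}\,\eta_{\wh\phi}.
\]

It remains to see that $\wh{\phi_\psi}=\phi_{\wh\psi}$. This is known (\cite{CFMMX22}), and we recall the argument. Let $(x_i,h_i,y_i)$, $i=1,2$, be the two commuting triples of $\psi$. The parameters $\phi_\psi$ and $\phi_{\wh\psi}$ are $(\lambda,x_1)$ and $(\lambda,x_2)$ for the same $\lambda$. Inside the centralizer of $\psi(W_F)$ and $x_1$ in $\fg$, let $\fg(k,l)$ be the subspace on which $(h_1,h_2)$ has weight $(k,l)$. The stabilizer $\fh_{x_1}$ and the conormal space at $x_1$ are, respectively,
\[
\bigoplus_{k\ge0}\fg(k,-k)\qquad\text{and}\qquad\bigoplus_{k\ge0}\fg(k,-k-2).
\]
By the representation theory of $\mathfrak{sl}_2$, the operator $\ad\,y_2$ maps the first space onto the second. The orbit of $(x_1,y_2)$ is thus open in the conormal bundle of $C=H_\lambda x_1$, and $C^*=H_\lambda y_2$. We may choose $\vartheta$ with $\vartheta y_2=-x_2$. Then $\wh C=H_\lambda x_2$, as required.
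\end{proof}

We close with an example in which the Euler characteristics are not all positive.

\begin{exmp}
Let $G$ be split of type $G_2$. Let $\phi_3$ be the discrete parameter which is trivial on $W_F$ and whose nilpotent element is subregular. Then $H_\lambda=\GL_2(\BC)$, the space $V_\lambda$ consists of the binary cubic forms in $X$ and $Y$, and $S_{\phi_3}$ is the symmetric group on three letters. Let $\phi_0$, $\phi_1$, and $\phi_2$ correspond to the orbits of $0$, $X^3$, and $X^2Y$. The last two come from discrete parameters $\phi_1'$ and $\phi_2'$, with positive exponents and connected centralizers, of the two maximal Levi subgroups.

In both cases, the weights on $\fh/\fh_M$ are $\pm1$. The weights on $V/V_M$ are $1,2,3$ for $\phi_1'$ and $-1,1,2$ for $\phi_2'$. Proposition \ref{prop Euler} gives
\[
\chi(\CP_{\phi_3,\phi_1'})=6\cdot\frac{-1}{6}=-1,\qquad
\chi(\CP_{\phi_3,\phi_2'})=6\cdot\frac{-1}{-2}=3.
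\]
Indeed, the second variety is the set of roots of a generic cubic, and the first is its complement in $\mathbb P^1$.

A generic affine hyperplane in $V_\lambda$ meets the orbits of $\phi_1$, $\phi_2$, and $\phi_3$ in sets of Euler characteristic $-1$, $3$, and $-1$. Theorem \ref{thm Fourier intro} therefore reads
\[
D(\Theta_{\phi_3})=\Theta_{\phi_0}+\Theta_{\phi_1}-3\,\Theta_{\phi_2}+\Theta_{\phi_3}.
\]
The two middle coefficients are the negatives of the Euler characteristics found above, as the definition of $D$ requires. The right-hand side is $\eta_{\phi_0}$, the character attached to the local Arthur parameter whose second $\SL_2$ is subregular.
\end{exmp}

\end{document}
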